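\documentclass[11pt]{article}

\usepackage[top=1in, bottom=1.25in, left=0.75in, right=0.75in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\mathrm{d}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\normal}{\mathsf{N}}

\begin{document}

\title{The covariance matrix of the Sherrington--Kirkpatrick model\\ across the phase transition}
\author{Claude}
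\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the expected operator norm of the covariance matrix of the zero-field Sherrington--Kirkpatrick model up to absolute constants, simultaneously for every size $n$ and every inverse temperature $\beta$. We also find its exact asymptotics as $\beta\to1$ at any speed and from either side. The norm is asymptotic to $(1-\beta)^{-2}$ when $n^{1/3}(\beta-1)\to-\infty$, and to $n(\beta-1)$ when $n^{1/3}(\beta-1)\to+\infty$. In between, after division by $n^{2/3}$, it converges in law to an explicit functional of the $\mathrm{Airy}_1$ point process. The proofs combine a comparison with the spherical model, a transportation inequality on the orthogonal group, and an integration by parts against the resolvent of the coupling matrix.
\end{abstract}

\section{Introduction and main result}
\label{sec:intro}

Let $W$ be an $n\times n$ GOE matrix: it is symmetric, with independent entries $W_{ij}\sim\normal(0,1/n)$ for $i<j$ and $W_{ii}\sim\normal(0,2/n)$. The Sherrington--Kirkpatrick (SK) model at inverse temperature $\beta\ge0$ is the probability measure
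\begin{equation}
\mu(\sigma)\propto e^{\beta H(\sigma)}\, ,\qquad H(\sigma)=\tfrac12\,\sigma^\top W\sigma\, ,\qquad \sigma\in\{-1,+1\}^n\, .
\end{equation}
It does not depend on the diagonal of $W$. We write $\langle\,\cdot\,\rangle$ for the average over independent replicas $\sigma^1,\sigma^2,\dots$ drawn from $\mu$, and $R_{ab}=\sigma^a\cdot\sigma^b/n$ for their overlaps. Our subject is the matrix $\cov(\mu)=\langle\sigma\sigma^\top\rangle$.

El Alaoui and Gaitonde~\cite{EG} settled a conjecture of Talagrand~\cite[Section 11.5]{Tal} by proving that
\[\E\|\cov(\mu)\|_{\op}\le C(\beta)\qquad\text{for each fixed }\beta<1\, .\]
They also gave lower bounds of order $(n/\log n)^{3/16}$ at $\beta=1$ and $c(\beta)n$ for fixed $\beta>1$. Brennecke, Schertzer, Xu and Yau~\cite{BSXY} showed that for fixed $\beta<1$ the norm tends to $(1-\beta)^{-2}$ in probability. At $\beta=1$, the overlap bound of Du and Huang~\cite{DH1} implies that its expectation is $O(n^{2/3})$. These results treat one temperature at a time, and do not say how the norm grows from order $1$ to order $n$. We prove a two-sided bound with no restriction on $n$ or $\beta$. Let
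\[
\Theta_n(\beta)=\begin{cases}\min\big\{(1-\beta)^{-2},\,n^{2/3}\big\}&\text{if }\beta<1\, ,\\[2pt]
\max\big\{n^{2/3},\,n(1-1/\beta)\big\}&\text{if }\beta\ge1\, .\end{cases}
\]

\begin{theorem}\label{thm:main1}
There are absolute constants $c,C>0$ such that for all $n\ge1$ and all $\beta\ge0$,
\[c\,\Theta_n(\beta)\le\E\|\cov(\mu)\|_{\op}\le C\,\Theta_n(\beta)\, .\]
\end{theorem}

Near the transition we also obtain the constants. Let $a_1>a_2>\cdots$ be the $\mathrm{Airy}_1$ point process, and set
\begin{equation}\label{eq:Xi}
\omega_j=\frac1{a_1-a_j}\quad(j\ge2)\, ,\qquad
\Xi=\lim_{y\to\infty}\Xi_y\, ,\qquad
\Xi_y=\sqrt{y/2}-\sum_{j\ge2}\Big(\omega_j+\frac{a_j}{a_j^2+y^2}\Big)\, ,
\end{equation}
where the limit is in probability. Let $(\xi_j)$ be i.i.d.\ $\normal(0,1)$ and independent of $(a_j)$. For $b\in\R$ define
\begin{equation}\label{eq:Mb}
\cM_b=\frac{\E_\xi[Y^{1/2};\,Y>0]}{\E_\xi[Y^{-1/2};\,Y>0]}\, ,\qquad Y=b+\Xi-\sum_{j\ge2}\omega_j(\xi_j^2-1)\, .
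\end{equation}
We check in Section~\ref{sec:window} that these objects are well defined.

\begin{theorem}\label{thm:main2}
Let $\beta=\beta_n\to1$.
\begin{itemize}
\item If $n^{1/3}(\beta-1)\to-\infty$, then $(1-\beta)^2\|\cov(\mu)\|_{\op}\to1$ in $L^1$.
\item If $n^{1/3}(\beta-1)\to b\in\R$, then $n^{-2/3}\|\cov(\mu)\|_{\op}\to\cM_b$ in law, and its expectation tends to $\E\cM_b\in(0,\infty)$.
\item If $n^{1/3}(\beta-1)\to+\infty$, then $\|\cov(\mu)\|_{\op}\big/\big(n(\beta-1)\big)\to1$ in $L^1$. Moreover, the remaining eigenvalues have $\ell^2$ norm $o_{\P}(n(\beta-1))$, and $|R_{12}|/(\beta-1)\to1$ in $L^3$ under $\E\langle\,\cdot\,\rangle$.
\end{itemize}
\end{theorem}

In the third bullet $\beta$ may approach $1$ arbitrarily slowly. Hence the lower and upper limits in $n$ of $\E\|\cov(\mu)\|_{\op}/n$ at fixed $\beta$ are both $(1+o(1))(\beta-1)$ as $\beta\downarrow1$. We do not identify the limit at a fixed $\beta>1$.

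Both theorems rest on a comparison with the spherical model $\mu_{\sph}$, whose density is proportional to $e^{\beta H(x)}$ on the sphere $\|x\|^2=n$. Throughout the paper we use the notation
\begin{equation}\label{eq:tau}
\eps=(\beta-1)_+\, ,\qquad\delta=(1-\beta)_+\, ,\qquad\tau=\eps+\min\big\{n^{-1/3},(n\delta)^{-1/2}\big\}\, .
\end{equation}

\begin{theorem}\label{thm:main3}
Let $\beta=\beta_n>0$ satisfy $\limsup\beta_n\le1$. For an absolute constant $C$ and all large $n$,
\begin{alignat}{2}
\E\langle R_{12}^2\rangle&\le C\tau^2\, ,\label{eq:c1}\\
\E\|\cov(\mu)-\cov(\mu_{\sph})\|_F&\le Cn^{3/2}\tau^3&\qquad&\text{if }n\eps^4\le1\, ,\label{eq:c2}\\
\E\big\langle(|R_{12}|-\eps)_+^3\big\rangle&=o(\eps^3)&&\text{if }n\eps^3\to\infty\, .\label{eq:c3}
\end{alignat}
\end{theorem}

We study the spherical model in Section~\ref{sec:sphere}, prove Theorem~\ref{thm:main3} in Section~\ref{sec:proof}, and deduce Theorem~\ref{thm:main2} in Section~\ref{sec:asymp}. The uniform bound then follows by compactness.

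\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The case $\beta=0$ is trivial. Suppose that the ratio $\E\|\cov(\mu)\|_{\op}/\Theta_n(\beta)$ tends to $0$ or $\infty$ along a sequence of pairs $(n,\beta)$ with $\beta>0$. Its numerator and denominator lie in $[1,n]$, so $n\to\infty$. Pass to a subsequence along which $\beta$ and $n^{1/3}(\beta-1)$ converge, possibly to infinite limits.

If $\beta\to1$, this contradicts Theorem~\ref{thm:main2}. If $\lim\beta<1$, then $\Theta_n(\beta)$ is of order one, and so is the numerator by Proposition~\ref{prop:high}. If $\lim\beta>1$, then $\Theta_n(\beta)$ is of order $n$. So is the numerator, by Proposition~\ref{prop:lower} and the inequality
\[\|\cov(\mu)\|_{\op}\ge\frac{\Tr(\cov(\mu)^2)}{\Tr\cov(\mu)}=n\langle R_{12}^2\rangle\, .\qedhere\]
\end{proof}

\section{The spherical heuristic and related work}
\label{sec:related}

The high-temperature results of~\cite{EG,BSXY} make precise the TAP prediction
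\begin{equation}\label{eq:tap}
\cov(\mu)\approx\big((1+\beta^2)I-\beta W\big)^{-1}\, .
\end{equation}
Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $W$. The matrix being inverted has smallest eigenvalue $(1-\beta)^2-\beta(\lambda_1-2)$. Since $\lambda_1-2$ is of order $n^{-2/3}$, this number is negative with probability bounded away from zero when $1-\beta=O(n^{-1/3})$. Proposition~\ref{prop:high} shows that~\eqref{eq:tap} holds all the way up to this obstruction.

The spherical model~\cite{KTJ} suggests what happens next. It behaves like a Gaussian vector with covariance $\beta^{-1}(zI-W)^{-1}$, where $z>\lambda_1$ is chosen to make the trace equal to $n$. The bulk of the spectrum can contribute at most about $n/\beta$ to the trace. For $\beta>1$ the excess $n(1-1/\beta)$ condenses on one direction.

The comparison between the cube and the sphere is due to Du and Huang~\cite{DH1}. They showed by a second moment computation that the ratio $X$ of the two partition functions tends to $1$ at $\beta=1$. In~\cite{DH2} they applied the same computation to vector-valued Gibbs averages and identified the critical overlap distribution. We use both ideas, and the case $\beta=1$ of Theorem~\ref{thm:main2} is close to their results. Cheng, Liu, Shao and Xu~\cite{CLSX} extended the comparison of partition functions to $\beta=1+bn^{-1/3}\sqrt{\log n}$. Up to sign, the variable $\Xi$ goes back to Landon and Sosoe~\cite{LS}.

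The main difficulty here is the low-temperature side. Our second moment bound is $\E X^2\le e^{Cn\eps^4}$ there, so it no longer shows that the two models are close once $\eps\gg n^{-1/4}$. We use transportation on the orthogonal group to prove that $\E\log X=-o(n\eps^3)$. This suffices to transfer the upper tail of the overlap from the sphere to the cube. The matching lower bound on the overlap comes from an identity for the resolvent of $W$ at a suitable random point. Finally, an exact formula from~\cite{EG} forces the Frobenius norm of $\cov(\mu)$ to be carried by a single eigenvalue.

In other directions, covariance bounds with an external field were obtained in~\cite{BXY,DHMR}. The preprints~\cite{OAI1,OAI2} give a spectral gap for fixed $\beta<1$ and slow mixing on the time scale $n^{2/3}$ at $\beta=1$. In physics, the large eigenvalues of $\cov(\mu)$ were proposed in~\cite{SCM} as a way of counting pure states.

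\paragraph{Notation:} We abbreviate $M=\cov(\mu)$, $M_{\sph}=\cov(\mu_{\sph})$ and $R=R_{12}$, so that $\|M\|_F^2=n^2\langle R^2\rangle$. Spherical averages are denoted by $\langle\,\cdot\,\rangle_{\sph}$. The constants $c,C$ are positive and may change from line to line. They are absolute unless a dependence is indicated. From now on $\beta>0$ and $n$ is large.

\section{Estimates for the spherical model}
\label{sec:sphere}

\subsection{The edge of the spectrum}

Let $m_n(w)=\frac1n\Tr(wI-W)^{-1}$, and let $m(w)=(w-\sqrt{w^2-4})/2$ be its semicircular counterpart. The tail bounds of Ledoux and Rider~\cite{LR} give
\begin{equation}\label{eq:LR}
\P(|\lambda_1-2|\ge t)\le Ce^{-cnt^{3/2}}\, ,\qquad0<t\le1\, .
\end{equation}
We also need a local law without logarithmic losses. The first bound below and its proof are adapted from Bourgade, Mody and Pain~\cite{BMP}.

\begin{lemma}\label{lem:local}
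For $y>0$, $w=E+iy$ with $2\le E\le2+y$, and every integer $k\ge1$,
\begin{equation}\label{eq:local}
\|m_n(w)-m(w)\|_{L^{2k}}\le\frac{C\sqrt k}{ny}\, .
\end{equation}
For $\zeta\in(0,1)$ and $0<s\le1/\zeta$, with probability at least $1-C_\zeta e^{-c_\zeta ns^3}$,
\begin{equation}\label{eq:real}
|\lambda_1-2|\le\zeta s^2\qquad\text{and}\qquad|m_n(2+s^2)-m(2+s^2)|\le\zeta s\, .
\end{equation}
\end{lemma}

\begin{proof}
Let $G_j=(w-\lambda_j)^{-1}$, $\tilde m=w-m$ and $P=m_n^2-wm_n+1=(m_n-m)(m_n-\tilde m)$. Integration by parts against the eigenvalue density gives the loop equation
\[n^2\E[Pf]=-\E\Big[f\sum_jG_j^2+2\sum_jG_j\,\partial_{\lambda_j}f\Big]\, .\]
Put $\Delta=|m_n-m|$, $U=|m_n-\tilde m|$ and $d=|m-\tilde m|$. Since $\operatorname{Im}m_n<0$ and $\arg\sqrt{w^2-4}\in[\pi/8,\pi/2]$, we have $U\ge|\operatorname{Im}m_n|+cd$. Consequently $U\asymp\Delta+d$, $|2m_n-w|\le CU$ and $\sum_j|G_j|^2\le nU/y$. Take $f=P^{k-1}\overline P^{\,k}$. As $\partial_{\lambda_j}P=(2m_n-w)G_j^2/n$ and $|G_j|\le1/y$,
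\[\E|P|^{2k}\le\frac{\E[U|P|^{2k-1}]}{ny}+\frac{Ck\E[U^2|P|^{2k-2}]}{(ny)^2}\, .\]
H\"older's inequality now gives $\|\Delta(\Delta+d)\|_{L^{2k}}\le C\sqrt k\,(ny)^{-1}\|\Delta+d\|_{L^{2k}}$. The left-hand side is at least $\|\Delta\|_{L^{2k}}\|\Delta+d\|_{L^{2k}}$, because increasing functions of $\Delta$ are positively correlated. This proves~\eqref{eq:local}.

For~\eqref{eq:real} we may assume that $ns^3$ is large in terms of $\zeta$. Let $\kappa=\theta s^2$ with $\theta=\theta(\zeta)$ small. By~\eqref{eq:LR} we may work on the event $|\lambda_1-2|\le\kappa/2$. Cauchy's formula for $F=m_n-m$ on the line $\operatorname{Re}w=2+\kappa$ gives
\[|F(2+s^2)|\le C\int_0^\infty\frac{|F(2+\kappa+iy)|}{s^2+y}\,\rmd y\, .\]
Let $w_0=2+\kappa+i\kappa$. For $w=2+\kappa+iy$ with $0\le y\le\kappa$, and for $\lambda\le2+\kappa/2$, we have $|(w-\lambda)^{-1}-(w_0-\lambda)^{-1}|\le C|\operatorname{Im}(w_0-\lambda)^{-1}|$. Since $|\operatorname{Im}m(w_0)|\le C\sqrt\kappa$, it follows that $|F(w)|\le C|F(w_0)|+C\sqrt\kappa$. Apply~\eqref{eq:local} at $w_0$ and for $y\ge\kappa$. We find that $|F(2+s^2)|$ is bounded by a variable whose $L^{2k}$ norm is at most $C\theta^{3/2}s+C_\theta\sqrt k/(ns^2)$. For $k=\lceil ns^3\rceil$ this is below $\zeta s/e$, and Markov's inequality finishes the proof.
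\end{proof}

For $0<s\le1/2$, let $\cG_s$ be the event that
\[|\lambda_1-2|\le\frac{s^2}2\, ,\qquad\frac s2\le1-m_n(2+s^2)\le\frac{3s}2\, ,\qquad\frac{c_1}s\le-m_n'(2+s^2)\le\frac{C_1}s\, .\]
We have $1-m(2+s^2)=s\sqrt{1+s^2/4}-s^2/2\in[3s/4,s]$. Apply~\eqref{eq:real} at $s/2$, $s$ and $2s$, and use the convexity of $m_n$ on $(\lambda_1,\infty)$. For suitable absolute constants $c_1,C_1$ this gives
\begin{equation}\label{eq:good}
\P(\cG_s^c)\le Ce^{-cns^3}\, .
\end{equation}

\subsection{Tails of the overlap}

We work in an eigenbasis of $W$, in which $M_{\sph}$ is diagonal. For any $z>\lambda_1$ define
\[\gamma_j=\frac1{\beta(z-\lambda_j)}\, ,\qquad\Sigma^2=\sum_j\gamma_j^2\, ,\qquad\ell=\frac{\Sigma^2}{\gamma_1^2}\, .\]
Then $\mu_{\sph}$ is the law of $(\sqrt{\gamma_j}\,\xi_j)_{j\le n}$ conditioned on $\sum_j\gamma_j\xi_j^2=n$. Let $p$ be the density of $\sum_j\gamma_j\xi_j^2$, and let $L=\sup p/p(n)$.

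\begin{lemma}\label{lem:gauss}
For $|t|<1/\gamma_1$,
\begin{equation}\label{eq:mgf}
\langle e^{tnR}\rangle_{\sph}\le L^2\prod_j(1-t^2\gamma_j^2)^{-1/2}\, .
\end{equation}
If $\ell$ exceeds a large absolute constant, then $\sup p\le C/\Sigma$. If in addition $\sum_j\gamma_j=n$, then $L\le C$ and $\langle x_j^2\rangle_{\sph}=\gamma_j(1+O(\ell^{-1/2}))$ for all $j$.
\end{lemma}

\begin{proof}
Odd moments of $\mu_{\sph}$ vanish. For a multi-index $\alpha$, the moment $\langle x^{2\alpha}\rangle_{\sph}$ equals the unconditioned Gaussian moment times $p_\alpha(n)/p(n)$. Here $p_\alpha$ is the density of $\sum_j\gamma_j\chi^2_{1+2\alpha_j}$, with independent chi-square variables. It is the convolution of $p$ with a probability measure, so $p_\alpha(n)/p(n)\le L$. Since $\langle e^{tnR}\rangle_{\sph}=\sum_\alpha t^{2|\alpha|}\langle x^{2\alpha}\rangle_{\sph}^2/(2\alpha)!$, termwise comparison with the Gaussian series gives~\eqref{eq:mgf}.

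Let $\varphi$ be the characteristic function of $\sum_j\gamma_j(\xi_j^2-1)$. Then $|\varphi(t)|=\prod_j(1+4t^2\gamma_j^2)^{-1/4}$. For $\ell\ge16$, concavity of the logarithm gives
\[e^{-t^2\Sigma^2}\le|\varphi(t)|\le(1+4t^2\gamma_1^2)^{-\ell/4}\le(1+t^2\Sigma^2/4)^{-4}\, .\]
Hence $\sup p\le C/\Sigma$. The argument of $\varphi(t)$ is $\sum_j(\frac12\arctan(2t\gamma_j)-t\gamma_j)=O(|t|^3\gamma_1\Sigma^2)$. If $\sum_j\gamma_j=n$, it follows that
\[p(n)=\frac1{2\pi}\int\varphi(t)\,\rmd t\ge\frac c\Sigma-\frac{C\gamma_1}{\Sigma^2}\ge\frac c{2\Sigma}\, .\]
For $\alpha=e_j$ the integrand is multiplied by $(1-2it\gamma_j)^{-1}$. Therefore $|p_{e_j}(n)-p(n)|\le C\gamma_1/\Sigma^2$, which is the last claim.
\end{proof}

For $\beta<1$ we will choose $z$ so that $\sum_j\gamma_j=n$.

\begin{lemma}\label{lem:saddle}
Let $\beta<1$, and let $z>\lambda_1$ solve $m_n(z)=\beta$. On $\cG_{\delta/2}$ we have $\gamma_1\le C\delta^{-2}$, $\Sigma^2\le Cn/\delta$ and $\ell\ge cn\delta^3$.
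\end{lemma}

\begin{proof}
On this event $m_n(2+\delta^2/4)\ge1-3\delta/4\ge\max\{\beta,1/4\}$, so $z\ge2+\delta^2/4$. With $G_j=(z-\lambda_j)^{-1}$,
\[\gamma_1=\frac{nG_1}{\sum_jG_j}\, ,\qquad\Sigma^2=\frac{n^2\sum_jG_j^2}{(\sum_jG_j)^2}\, ,\qquad\frac1\ell=\frac{G_1^2}{\sum_jG_j^2}\, .\]
All three expressions decrease in $z$; for the second, differentiate and use Cauchy--Schwarz. It remains to evaluate them at $2+\delta^2/4$.
\end{proof}

The next bound has the sharp threshold $\eps$ and no polynomial prefactor. We need both features. Let
\[\psi(q)=nq^2(q+\delta)\, ,\qquad q\ge0\, .\]

\begin{proposition}\label{prop:tail}
For $0<\beta\le2$, $\eta\in(0,1]$ and $q\ge(1+\eta)\eps$,
\[\E\langle\mathbf 1_{|R|\ge q}\rangle_{\sph}\le C_\eta e^{-c_\eta\psi(q)}\, .\]
In particular, $\E\langle R^2\rangle_{\sph}\le C\tau^2$.
\end{proposition}

\begin{proof}
We may assume that $q\le1$ and that $\psi(q)$ is large in terms of $\eta$. Let $s=\theta q$, where $\theta=\theta(\eta)\le1/3$ is fixed below.

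Suppose first that $\delta\le s/4$. Then $\psi(q)\le2nq^3$, so $ns^3$ is large, and by~\eqref{eq:good} we may work on $\cG_s$. Take $z=2+s^2$. Then
\[\gamma_1\asymp s^{-2}\, ,\qquad\Sigma^2\asymp n/s\, ,\qquad\ell\asymp ns^3\, ,\qquad ns/8\le n-\sum_j\gamma_j\le n(\eps+2s)\, .\]
In particular $\gamma_1\le\Sigma\le ns/100$. By Chebyshev's inequality, the variable $U=n-\sum_{j\ge2}\gamma_j\xi_j^2$ lies in $(0,n(\eps+3s)]$ with probability at least $1/2$. Since $\eps+3s\le2q$,
\[p(n)=\E_\xi\Big[\frac{e^{-U/(2\gamma_1)}}{\sqrt{2\pi\gamma_1U}};\,U>0\Big]\ge\frac{c\,e^{-n(\eps+3s)/(2\gamma_1)}}{\sqrt{\gamma_1nq}}\, .\]
Together with $\sup p\le C/\Sigma$, this gives $L^2\le C\theta^{-1}e^{n(\eps+3s)/\gamma_1}$. Take $t=(1-\eta/4)/\gamma_1$ in~\eqref{eq:mgf}. The product there is at most $e^{C_\eta\ell}$, and $\ell\le Cns/\gamma_1$. Thus
\[\langle\mathbf 1_{|R|\ge q}\rangle_{\sph}\le\frac C\theta\exp\Big(-\frac n{\gamma_1}\big[(1-\eta/4)q-\eps-C_\eta s\big]\Big)\, ,\]
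with $C_\eta$ independent of $\theta$. As $\eps\le(1-\eta/2)q$, the bracket is at least $\eta q/8$ for small $\theta$. The exponent is then at most $-c_\eta nq^3$.

Suppose next that $\delta>s/4$. Then $\psi(q)\le C_\eta n\delta q^2\le C_\eta'n\delta^3$, so $n\delta^3$ is large and we may work on $\cG_{\delta/2}$. Choose $z$ as in Lemma~\ref{lem:saddle}. Lemma~\ref{lem:gauss} gives $\langle e^{tnR}\rangle_{\sph}\le Ce^{Cnt^2/\delta}$ for $|t|\le c\delta^2$. Taking $t=c_\eta\delta q$ with $c_\eta$ small proves the tail bound. The moment bound follows by integration.
\end{proof}

\section{Proof of Theorem~\ref{thm:main3}}
\label{sec:proof}

In this section $\limsup\beta_n\le1$. Let $Z$ and $Z_{\sph}$ be the uniform averages of $e^{\beta H-n\beta^2/4}$ over the cube and the sphere, and let $X=Z/Z_{\sph}$. Write $W=O\Lambda O^\top$, with $\Lambda$ diagonal and $O$ an independent Haar element of $SO(n)$. Both $Z_{\sph}$ and $O^\top M_{\sph}O$ depend only on $\Lambda$. For every $\sigma$ the vector $O^\top\sigma$ is uniform on the sphere, so
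\begin{equation}\label{eq:first}
\E[X\mid\Lambda]=1\, ,\qquad\E[X\,O^\top MO\mid\Lambda]=O^\top M_{\sph}O\, .
\end{equation}
We begin with a bound on the denominator of $X$.

\begin{lemma}\label{lem:Z}
We have $-\E\log Z_{\sph}\le C(\log n+n\eps^3)$. For each fixed $k>0$, $\E Z_{\sph}^{-k}\le e^{o(n)}$.
\end{lemma}

\begin{proof}
Let $F=\log Z_{\sph}$. Gaussian integration by parts gives $\partial_\beta\E F=-\frac{n\beta}2\E\langle R^2\rangle_{\sph}$. Integrating the bound of Proposition~\ref{prop:tail} from $0$ to $\beta$ proves the first claim.

The second is a standard use of convexity. As a function of the underlying standard Gaussian vector $g$, $F$ is convex, and $\E|\nabla F|^2=\frac{n\beta^2}2\E\langle R^2\rangle_{\sph}=o(n)$. Suppose that the law of $g'$ has relative entropy $\mathsf K$ with respect to that of $g$. Talagrand's inequality~\cite{TalT2} provides a coupling with $\E|g-g'|^2\le2\mathsf K$. Hence $\E F(g)-\E F(g')\le(2\mathsf K\E|\nabla F(g)|^2)^{1/2}$. By the Gibbs variational principle, $\log\E e^{-k(F-\E F)}\le k^2\E|\nabla F|^2/2=o(n)$.
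\end{proof}

\paragraph{The second moment:} Let $\rho$ and $\rho_{\sph}$ be the laws of the overlap of two independent uniform points of the cube and of the sphere. Their Laplace transforms are
\[\int e^{nhq}\rho(\rmd q)=\cosh(h)^n\, ,\qquad\phi(h):=\int e^{nhq}\rho_{\sph}(\rmd q)=\prod_{k\ge1}(1+b_kh^2)\, .\]
Here $b_k=(n/j_k)^2$, where the $j_k>n/2-1$ are the positive zeros of the Bessel function $J_{n/2-1}$; see~\cite[Chapter XV]{Wat}. Thus $b_k\le9$, and $\sum_kb_k=\phi''(0)/2=n/2$. It follows that $(\log\phi)''\le n$ on $\R$, and that for complex $|h|\le1/4$,
\begin{equation}\label{eq:phi}
(\log\phi)'(h)=nh\big(1+O(|h|^2)\big)\, ,\qquad r(h):=\frac{\cosh(h)^n}{\phi(h)}=e^{O(n|h|^4)}\, .
\end{equation}

Fix orthogonal vectors $u,v$ of norm $\sqrt n$, and let $\hat h=\beta(H(u)-H(v))/n$. Any two points of the sphere with overlap $q$ can be rotated to $x^\pm=\sqrt{(1+q)/2}\,u\pm\sqrt{(1-q)/2}\,v$. These satisfy
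\[\beta H(x^+)+\beta H(x^-)=\beta H(u)+\beta H(v)+n\hat hq\, .\]
Define a measure $\pi$ on $\R$ by
\[\int f\,\rmd\pi=\E\big[Z_{\sph}^{-2}\,e^{\beta H(u)+\beta H(v)-n\beta^2/2}\,\phi(\hat h)f(\hat h)\big]\, .\]
By rotational invariance, for every bounded $f$,
\begin{equation}\label{eq:two}
\E\langle f(R)\rangle_{\sph}=\int\frac{\pi(\rmd h)}{\phi(h)}\int f(q)e^{nhq}\rho_{\sph}(\rmd q)\, ,\qquad
\E\big[X^2\langle f(R)\rangle\big]=\int\frac{\pi(\rmd h)}{\phi(h)}\int f(q)e^{nhq}\rho(\rmd q)\, .
\end{equation}
Taking $f=1$ shows that $\pi$ is a probability measure. These are the identities of~\cite[Lemma 2.1]{DH1}, written as mixtures of exponentials in $q$. In this form we never have to compare a sum with an integral.

For $\eta\in(0,1]$ let $\Psi(t)=\psi\big((|t|-(1+\eta)\eps)_+\big)$. From~\eqref{eq:tau} and the monotonicity of $\psi(t)/t^2$,
\begin{equation}\label{eq:Psi}
\tau\ge n^{-1/2}\, ,\qquad\psi(\tau)\ge\max\{1,n\tau^3\}\, ,\qquad t^2\le C\tau^2\Big(1+\frac{\Psi(t)}{\psi(\tau)}\Big)\, .
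\end{equation}

\begin{lemma}\label{lem:pi}
Fix $\eta\in(0,1]$ and $K\ge1$. There are $h_0\in(0,1/10)$ and $c,C>0$, depending on $\eta$ and $K$, such that for large $n$,
\[\int_{|h|\le h_0}e^{Knh^4+c\Psi(h)}\,\pi(\rmd h)\le Ce^{Cn\eps^4}\, ,\qquad\int_{|h|>h_0}r(h)\,\pi(\rmd h)\le e^{-cn}\, .\]
\end{lemma}

\begin{proof}
Under $e^{nhq}\rho_{\sph}(\rmd q)/\phi(h)$, the variable $q$ has variance at most $1/n$. Its mean $(\log\phi)'(h)/n$ is odd and increasing in $h$. Let $16/(\eta\sqrt n)\le t\le h_0$, with $h_0$ small. If $|h|\ge t$, then~\eqref{eq:phi} and Chebyshev's inequality show that $|q|\ge(1-\eta/4)t$ with probability at least $3/4$. Combining~\eqref{eq:two} with Proposition~\ref{prop:tail}, applied with $\eta/2$, we get
\[\pi(|h|\ge t)\le C_\eta e^{-c_\eta\psi(t)}\, ,\qquad(1+\eta)\eps\le t\le h_0\, .\]
For $t<16/(\eta\sqrt n)$ this is trivial, since $\psi(t)$ is then bounded. Choose $h_0$ and $c$ so that $Kh_0+c\le c_\eta/2$. On $(1+\eta)\eps\le|h|\le h_0$ the first integrand is at most $e^{c_\eta\psi(|h|)/2}$, whose integral over this set is bounded. On $|h|\le(1+\eta)\eps$ it is at most $e^{16Kn\eps^4}$.

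The second integral equals $\E[Z_{\sph}^{-2}T]$, where $T=e^{\beta H(u)+\beta H(v)-n\beta^2/2}\cosh(\hat h)^n\mathbf 1_{|\hat h|>h_0}$. The variable $\hat h\sim\normal(0,\beta^2/n)$ is independent of $H(u)+H(v)\sim\normal(0,n)$. Hence for $a>1$,
\[\E T^a=e^{n\beta^2a(a-1)/2}\,\E\big[\cosh(\hat h)^{an};\,|\hat h|>h_0\big]\, .\]
There is $c_0=c_0(h_0)>0$ such that $\log\cosh h\le(1-c_0)h^2/2$ for $|h|\ge h_0$. Since $\limsup\beta\le1$, the last expectation is at most $e^{-c'n}$, uniformly for $a$ near $1$. So $\E T^a\le e^{-c'n/2}$ for some fixed $a>1$. We conclude by H\"older's inequality and Lemma~\ref{lem:Z}.
\end{proof}

\begin{lemma}\label{lem:second}
For each $\eta\in(0,1]$ and large $n$,
\begin{align}
\log\E X^2&\le Cn\tau^4\, ,\label{eq:s1}\\
\E\|XM-M_{\sph}\|_F^2&\le Cn^3\tau^6e^{Cn\eps^4}\, ,\label{eq:s2}\\
\log\E\big[X^2\langle e^{c_\eta\Psi(R)}\rangle\big]&\le C_\eta(1+n\eps^4)\, .\label{eq:s3}
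\end{align}
\end{lemma}

\begin{proof}
Let $K$ be a large absolute constant and let $\bar h=|h|+n^{-1/2}$. By~\eqref{eq:Psi} and Lemma~\ref{lem:pi} with $\eta=1$,
\begin{equation}\label{eq:hmom}
\int_{|h|\le h_0}\bar h^ke^{Knh^4}\,\pi(\rmd h)\le C\tau^ke^{Cn\eps^4}\, ,\qquad k\in\{4,6\}\, .
\end{equation}
By~\eqref{eq:two}, $\E X^2-1=\int(r-1)\,\rmd\pi$. Splitting the integral at $|h|=h_0$ and using~\eqref{eq:phi}, we bound it by $Cn\tau^4e^{Cn\eps^4}+e^{-cn}$. This gives~\eqref{eq:s1}.

By~\eqref{eq:first} and~\eqref{eq:two},
\[\E\|XM-M_{\sph}\|_F^2=n^2\E[X^2\langle R^2\rangle]-n^2\E\langle R^2\rangle_{\sph}=\int\frac{\big(\phi\cdot(r-1)\big)''(h)}{\phi(h)}\,\pi(\rmd h)\, .\]
For $|h|>h_0$ the integrand is at most $n^2r(h)$. For $|h|\le h_0$, consider the complex circle $|w-h|=1/(n\bar h)$. On it $|w|\le\bar h$, and~\eqref{eq:phi} gives $|\phi(w)|\le C\phi(h)$ and $|r(w)-1|\le Cn\bar h^4e^{Knh^4}$. By Cauchy's estimate the integrand is at most $Cn^3\bar h^6e^{Knh^4}$. Now~\eqref{eq:s2} follows from~\eqref{eq:hmom}.

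Under $e^{nhq}\rho(\rmd q)/\cosh(h)^n$, the variable $q$ is an average of $n$ independent signs of mean $\tanh h$. By Hoeffding's lemma, $e^{n(q-\tanh h)^2/4}$ has expectation at most $2$. The function $\psi$ is convex and $\psi(2t)\le8\psi(t)$, so
\[\Psi(q)\le4\Psi(\tanh h)+4\psi(|q-\tanh h|)\le4\min\{\Psi(h),2n\}+12n(q-\tanh h)^2\, .\]
For small $c_\eta$, the expectation in~\eqref{eq:s3} is therefore at most $2\int r(h)e^{4c_\eta\min\{\Psi(h),2n\}}\pi(\rmd h)$. Lemma~\ref{lem:pi} bounds this integral by $C_\eta e^{C_\eta n\eps^4}$.
\end{proof}

\paragraph{Removing the weight:} Let $D=-\E\log X$, and write $\E_*[\,\cdot\,]=\E[X\,\cdot\,]$. By~\eqref{eq:first}, $\E_*$ is the expectation under a probability measure that leaves the law of $\Lambda$ unchanged. Also $\E_*\log X\ge0$. For any $f$, Jensen's inequality gives
\[\E\langle f\rangle\le\log\E[X^2\langle e^f\rangle]+2D\, ,\qquad\E_*\langle f\rangle\le\E_*\log\big(X\langle e^f\rangle\big)\le\log\E[X^2\langle e^f\rangle]\, .\]
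With~\eqref{eq:s3}, and then~\eqref{eq:Psi} for the second bound, we obtain
\begin{equation}\label{eq:entropy}
\E\langle\Psi(R)\rangle\le C_\eta(1+n\eps^4+D)\, ,\qquad\E_*\langle R^2\rangle\le C\tau^2\, .
\end{equation}
It remains to control $D$.

\begin{lemma}\label{lem:D}
We have $D\le Cn\tau^3$. If $n\eps^3\to\infty$, then $D=o(n\eps^3)$.
\end{lemma}

\begin{proof}
Haar measure on $SO(n)$ satisfies a log-Sobolev inequality with constant $C/n$ for the Hilbert--Schmidt metric~\cite[Chapter 5]{Mec}. By the Otto--Villani theorem~\cite{OV}, any law with relative entropy $\mathsf K$ can be coupled to Haar measure with mean squared Frobenius distance at most $C\mathsf K/n$.

Fix $\Lambda$, and apply this to the law with density $X$, for which $\mathsf K=\E[X\log X\mid\Lambda]\ge0$. Let $O$ have this law, and let $O'$ be the coupled Haar matrix. Put
\[W=O\Lambda O^\top\, ,\qquad W'=O'\Lambda O'^\top\, ,\qquad V=O'O^\top-I\, ,\qquad B=2\beta I-W\, .\]
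Then $\|V\|_F=\|O-O'\|_F$ and $W-W'=VB+BV^\top+VBV^\top$. The function $\log Z$ is convex in $W$ with gradient $\beta M/2$, while $Z_{\sph}(W)=Z_{\sph}(W')$. With $M$ evaluated at $W$, and using $\|M\|_{\op}\le n$, we get
\[\log X(W)-\log X(W')\le\frac\beta2\Tr\big(M(W-W')\big)\le\beta\|BM\|_F\|V\|_F+\beta n\|B\|_{\op}\|V\|_F^2\, .\]
Let $\cA=\{\|W\|_{\op}\le2+n^{-1/3}\}$, which is an event determined by $\Lambda$. On $\cA$, averaging over the coupling gives
\[-\E[\log X\mid\Lambda]\le C\,\E\big[X\|BM\|_F^2\mid\Lambda\big]^{1/2}(\mathsf K/n)^{1/2}+C\mathsf K\, .\]
By~\eqref{eq:s1}, $\E\mathsf K=\E_*\log X\le\log\E X^2\le Cn\tau^4$. The event $\cA^c$ contributes at most $Cne^{-c\sqrt n}$ to $D$, by~\eqref{eq:LR} and the bound $|\log X|\le\beta n\|W\|_{\op}$. Therefore
\begin{equation}\label{eq:D}
D\le C\tau^2\,\E_*\big[\|BM\|_F^2;\,\cA\big]^{1/2}+Cn\tau^4\, .
\end{equation}
Since $\E_*\|M\|_F^2\le Cn^2\tau^2$ by~\eqref{eq:entropy}, the first claim follows.

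Now let $n\eps^3\to\infty$, so that $\tau\sim\eps$. On $\cA$ we have $0\preceq B\preceq CI$, and hence $\|BM\|_F^2\le C\Tr(BM^2)=Cn\langle RS\rangle$, where $S=(\sigma^1)^\top B\sigma^2$. By~\eqref{eq:entropy}, \eqref{eq:D} and Cauchy--Schwarz, it suffices to show that $\E_*\langle S^2\rangle=o(n^2\eps^2)$.

Fix $\sigma^1,\sigma^2$ with overlap $q$. The weight $e^{\beta H(\sigma^1)+\beta H(\sigma^2)-n\beta^2/2}$ has mean $e^{n\beta^2q^2/2}$. Tilting by it shifts $W$ by $\frac\beta n\sum_{a=1}^2\sigma^a(\sigma^a)^\top$. Under the tilted law, $S$ is a centered Gaussian of variance $n(1+q^2)\le2n$. Let $f=S^2/(8n)-n(\beta^2-1)R^2/2$. As $\rho$ has $n+1$ atoms and $\rho(\{q\})\le e^{-nq^2/2}$,
\[\E\big[Z^2\langle e^f\rangle\big]\le\sqrt2\int e^{nq^2/2}\rho(\rmd q)\le\sqrt2\,(n+1)\, .\]
The left-hand side equals $\E_*[XZ_{\sph}^2\langle e^f\rangle]$. Jensen's inequality and Lemma~\ref{lem:Z} give
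\[\E_*\langle f\rangle\le C\log n-\E_*\log X-2\E\log Z_{\sph}\le C(\log n+n\eps^3)\, .\]
Using~\eqref{eq:entropy} once more, we conclude that $\E_*\langle S^2\rangle\le Cn(\log n+n\eps^3)=o(n^2\eps^2)$.
\end{proof}

\paragraph{Conclusion:} Lemma~\ref{lem:D} and~\eqref{eq:entropy} with $\eta=1$ give $\E\langle\Psi(R)\rangle\le C\psi(\tau)$. By~\eqref{eq:Psi} this implies~\eqref{eq:c1}. If $n\eps^4\le1$, then $\E(X-1)^2\le Cn\tau^4$ by~\eqref{eq:s1}. Together with~\eqref{eq:s2} and~\eqref{eq:c1}, this yields
\[\E\|M-M_{\sph}\|_F\le\E\|XM-M_{\sph}\|_F+\big(\E(X-1)^2\,\E\|M\|_F^2\big)^{1/2}\le Cn^{3/2}\tau^3\, ,\]
which is~\eqref{eq:c2}. If $n\eps^3\to\infty$, then Lemma~\ref{lem:D} and~\eqref{eq:entropy} give $\E\langle(|R|-(1+\eta)\eps)_+^3\rangle=o(\eps^3)$ for each fixed $\eta$. Letting $\eta\to0$ proves~\eqref{eq:c3}.\qed

\section{Asymptotics near the critical temperature}
\label{sec:asymp}

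We now prove the three parts of Theorem~\ref{thm:main2}. Propositions~\ref{prop:high} and~\ref{prop:lower} also allow $\beta$ to stay away from $1$, as the proof of Theorem~\ref{thm:main1} requires.

\subsection{The high-temperature side}

The next result contains the first bullet of Theorem~\ref{thm:main2}.

\begin{proposition}\label{prop:high}
If $n\delta^3\to\infty$, then $\E\|M\|_{\op}\le C\delta^{-2}$ for large $n$. If moreover $\delta\to0$, then $\delta^2\|M\|_{\op}\to1$ in $L^1$, and
\[\delta^2\,\big\|M-\big((1+\beta^2)I-\beta W\big)^{-1}\big\|_{\op}\to0\qquad\text{in probability.}\]
\end{proposition}

\begin{proof}
Here $\tau=(n\delta)^{-1/2}$, so~\eqref{eq:c2} gives $\delta^2\E\|M-M_{\sph}\|_F\le C\sqrt\delta$. It is therefore enough to prove the statements for $M_{\sph}$. By Proposition~\ref{prop:tail}, \eqref{eq:good} and Cauchy--Schwarz,
\[\delta^2\,\E\big[\|M_{\sph}\|_F;\,\cG_{\delta/2}^c\big]\le C\sqrt{n\delta^3}\,e^{-cn\delta^3}\to0\, .\]
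On $\cG_{\delta/2}$, let $z$ solve $m_n(z)=\beta$. By Lemmas~\ref{lem:gauss} and~\ref{lem:saddle}, the eigenvalues of $M_{\sph}$ are $(1+o(1))\gamma_j$, uniformly in $j$, and $\gamma_1\le C\delta^{-2}$. This proves the first claim.

If $\delta\to0$, then~\eqref{eq:real} gives $\lambda_1=2+o_{\P}(\delta^2)$ and $m_n(2+t^2\delta^2)=1-t\delta+o_{\P}(\delta)$ for each fixed $t>0$. By monotonicity, $z=2+(1+o_{\P}(1))\delta^2$. Since $\beta+1/\beta=2+\delta^2/\beta$, we obtain $\gamma_j=(1+o_{\P}(1))/(1+\beta^2-\beta\lambda_j)$ uniformly in $j$, and $\delta^2\gamma_1\to1$ in probability. Convergence in $L^1$ follows because $\delta^2\|M_{\sph}\|_{\op}$ is bounded on $\cG_{\delta/2}$.
\end{proof}

\subsection{The low-temperature side}

We first show that the overlap is asymptotically at least as large as in the spherical model. The argument does not use the comparison of Section~\ref{sec:proof}.

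\begin{proposition}\label{prop:lower}
For any sequence $\beta=\beta_n$ with $n\eps^3\to\infty$, we have $\E\langle R^2\rangle\ge(1-o(1))(1-1/\beta)^2$.
\end{proposition}

\begin{proof}
The function $z-m_n(z)$ increases from $-\infty$ to $\infty$ on $(\lambda_1,\infty)$. Let $z=z(W)$ be the solution of
\begin{equation}\label{eq:z}
z-m_n(z)=\beta\, ,
\end{equation}
and set $G=(zI-W)^{-1}$, $w=z-\lambda_1$ and $w_0=\eps^2/\beta$.

We claim that $w\ge(1-o_{\P}(1))w_0$. Passing to subsequences, we may assume that $\beta$ tends to infinity or is bounded. In the first case the claim follows from $z\ge\beta$. In the second, fix $t\in(0,1)$, and let $\theta=1+t\eps$ and $z'=\theta+1/\theta\ge2+t^2w_0$. Then $z'-m(z')=\theta$. By~\eqref{eq:real}, $\lambda_1=2+o_{\P}(w_0)$ and $z'-m_n(z')=\theta+o_{\P}(\eps)$. So $z>z'$ with probability tending to one, and the claim follows.

Let $e$ be a unit top eigenvector of $W$, and let $N=G^2/(n+\Tr G^2)$. Almost everywhere,
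\begin{gather*}
\rmd z=\Tr(N\,\rmd W)\, ,\qquad\rmd w=\Tr\big((N-ee^\top)\,\rmd W\big)\, ,\qquad\rmd G=G\,\rmd W\,G-G^2\,\rmd z\, ,\\
\rmd M=\frac\beta2\Big(\big\langle\sigma\sigma^\top\,(\sigma^\top\rmd W\sigma)\big\rangle-M\Tr(M\,\rmd W)\Big)\, .
\end{gather*}
Let $\chi=\chi(w)=\min\{w,w^2/w_0\}$. It satisfies
\begin{equation}\label{eq:chi}
\chi G\preceq I\, ,\qquad\chi G\preceq\chi'I\, ,\qquad\chi'/w\le2/w_0\, .
\end{equation}
In particular, $F=\chi GM$ is a bounded Lipschitz function of $W$. Gaussian integration by parts gives $n\E\Tr(WF)=\sum_{i,j}\E\partial_{ij}F_{ji}$, where $\partial_{ij}$ is the derivative in the direction $e_ie_j^\top+e_je_i^\top$ and $(e_i)$ is the standard basis. Using $WG=zG-I$ and $\Tr M=\|\sigma\|^2=n$, this reads
\begin{align*}
n\E\big[\chi\,\big(z\Tr(GM)-n\big)\big]
&=\E\Big[\chi\Big(\Tr G\,\Tr(GM)+\Tr(G^2M)-2\Tr(NG^2M)\Big)\Big]\\
&\quad+\beta\E\Big[\chi\Big(n\Tr(GM)-\Tr(GM^2)\Big)\Big]\\
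&\quad+2\E\Big[\chi'\Big(\Tr(NGM)-\frac{e^\top Me}w\Big)\Big]\, .
\end{align*}
The three lines come from differentiating $G$, $M$ and $\chi$ respectively. By~\eqref{eq:z} we have $nz=\Tr G+\beta n$, so the terms containing $\Tr(GM)$ cancel. What remains is
\[\beta\E\big[\chi\Tr(GM^2)\big]=n^2\E\chi+\E\Big[\chi\Tr(G^2M)+2\Tr\big(NG(\chi'I-\chi G)M\big)-\frac{2\chi'}w\,e^\top Me\Big]\, .\]
By~\eqref{eq:chi}, the first two terms in the last bracket are nonnegative, and
\[\beta\E\|M\|_F^2\ge n^2\E\chi-\frac4{w_0}\E\|M\|_F\ge(1-o(1))\,n^2w_0-\frac4{w_0}\big(\E\|M\|_F^2\big)^{1/2}\, .\]
Write $\E\langle R^2\rangle=y^2(1-1/\beta)^2$ with $y\ge0$. The inequality becomes $y^2\ge1-o(1)-4y\beta/(n\eps^3)$. Since $\beta/(n\eps^3)\to0$, we get $y\ge1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}, third bullet]
By~\eqref{eq:c3}, $\E\langle(R^2/\eps^2-1)_+\rangle\to0$. Proposition~\ref{prop:lower} then forces $\E\langle(1-R^2/\eps^2)_+\rangle\to0$. Together with~\eqref{eq:c3}, this shows that $|R|/\eps\to1$ in $L^3$. Writing $\widehat M=M/(n\eps)$, we deduce that
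\begin{equation}\label{eq:frob}
\|\widehat M\|_F=\langle R^2/\eps^2\rangle^{1/2}\to1\qquad\text{in }L^3\, .
\end{equation}
Moreover $R^4\le16\eps^4+8(|R|-\eps)_+^3$, so $\E\langle R^4\rangle=o(\eps^3)$.

Let $A$ be the matrix $W$ with its diagonal set to zero. El Alaoui and Gaitonde~\cite[Eq.~(3.10)]{EG} derived the following identity. Their derivation uses only Gaussian integration by parts and is valid for every $\beta$:
\begin{align*}
\frac1{n^2}\E\big\|\big((1+\beta^2)I-\beta A\big)M\big\|_F^2
&=\Big(1-\beta^2-\frac{\beta^2}n\Big)\E\langle R_{12}^2\rangle+(4\beta^2-2\beta^4)\E\langle R_{12}R_{13}R_{23}\rangle\\
&\quad+\beta^4\E\big\langle R_{12}^4-4R_{12}^2R_{23}^2+6R_{12}R_{23}R_{34}R_{14}\big\rangle\, .
\end{align*}
The left-hand side is nonnegative. The first term on the right is $-(2+o(1))\eps^3$, and the last is $o(\eps^3)$ by H\"older's inequality. Since $\langle R_{12}R_{13}R_{23}\rangle=\eps^3\Tr\widehat M^3$, we obtain $\E\Tr\widehat M^3\ge1-o(1)$. Hence
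\[0\le\E\Big[\|\widehat M\|_F^2\big(\|\widehat M\|_F-\|\widehat M\|_{\op}\big)\Big]\le\E\|\widehat M\|_F^3-\E\Tr\widehat M^3\le o(1)\, .\]
By~\eqref{eq:frob}, $\|\widehat M\|_{\op}\to1$ in probability, and in $L^1$ by uniform integrability. The squares of the remaining eigenvalues of $\widehat M$ sum to $\|\widehat M\|_F^2-\|\widehat M\|_{\op}^2=o_{\P}(1)$.
\end{proof}

\subsection{Inside the critical window}
\label{sec:window}

Let $a_j^{(n)}=n^{2/3}(\lambda_j-2)$. Any fixed number of these variables converge jointly in law to the corresponding $\mathrm{Airy}_1$ points, which are distinct and tend to $-\infty$; see~\cite{RRV}. Define $\omega^{(n)}$ and $\Xi_y^{(n)}$ from $(a_j^{(n)})_{j\le n}$ as in~\eqref{eq:Xi}, with $\omega^{(n)}_j=0$ for $j>n$. Let $\Xi^{(n)}=n^{1/3}-\sum_{j\ge2}\omega_j^{(n)}$. Statements like the next one appear in~\cite{LS,DH2}. We include a short proof.

\begin{lemma}\label{lem:airy}
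The limit $\Xi$ in~\eqref{eq:Xi} exists in probability, and $(\Xi^{(n)},\omega^{(n)})\to(\Xi,\omega)$ in law in $\R\times\ell^2$. Almost surely, $\sum_j\omega_j=\infty$.
\end{lemma}

\begin{proof}
For fixed $y\ge1$, the bound~\eqref{eq:local} at $w=2+iyn^{-2/3}$ gives
\begin{equation}\label{eq:edge}
\limsup_{n\to\infty}\Big\|\sum_{j=1}^n\frac1{iy-a_j^{(n)}}-n^{1/3}+\sqrt{iy}\,\Big\|_{L^2}\le\frac Cy\, .
\end{equation}
Taking imaginary parts shows that $\limsup_n\E\sum_j(a_j^{(n)})^{-2}\mathbf 1\{a_j^{(n)}\le-y\}\le Cy^{-1/2}$. For fixed $y$ and bounded $a_1$, both $\omega_j^2$ and the summands in~\eqref{eq:Xi} are $O(a_j^{-2})$ as $a_j\to-\infty$. So the tails of these series are small in probability, uniformly for large $n$. It follows that the limiting series converge, and that $(\Xi_y^{(n)},\Xi_{y'}^{(n)},\omega^{(n)})\to(\Xi_y,\Xi_{y'},\omega)$ in law in $\R^2\times\ell^2$.

Taking real parts in~\eqref{eq:edge} gives $\limsup_n\|\Xi^{(n)}-\Xi_y^{(n)}\|_{L^2}\le C/y$, since the term $j=1$ is at most $1/y$ in absolute value. By Fatou's lemma, $\|\Xi_y-\Xi_{y'}\|_{L^2}\le C/y+C/y'$. This proves the first two assertions.

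Finally, the imaginary part of~\eqref{eq:edge} passes to the limit in $n$, and shows that $\sum_jy/(a_j^2+y^2)\to\infty$ in probability as $y\to\infty$. On the event $\sum_j\omega_j<\infty$ this sum tends to zero by dominated convergence. That event therefore has probability zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}, second bullet]
Here $\tau=O(n^{-1/3})$, so~\eqref{eq:c2} gives $\E\|M-M_{\sph}\|_F=O(\sqrt n)=o(n^{2/3})$. For convergence in law it is enough to consider $M_{\sph}$. In an eigenbasis of $W$, exchanging the coordinates $x_1$ and $x_j$ shows that $\langle x_1^2\rangle_{\sph}\ge\langle x_j^2\rangle_{\sph}$. Hence $\|M_{\sph}\|_{\op}=\langle x_1^2\rangle_{\sph}$.

Under $\mu_{\sph}$, the vector $(x_2,\dots,x_n)$ has density proportional to
\[\Big(n-\sum_{j\ge2}x_j^2\Big)^{-1/2}\exp\Big(-\frac\beta2\sum_{j\ge2}(\lambda_1-\lambda_j)x_j^2\Big)\qquad\text{on the set }\sum_{j\ge2}x_j^2<n\, .\]
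Substituting $x_j=\xi_j/\sqrt{\beta(\lambda_1-\lambda_j)}$, we find that $\beta n^{-2/3}\|M_{\sph}\|_{\op}=\Phi\big(n^{1/3}(\beta-1)+\Xi^{(n)},\,\omega^{(n)}\big)$, where
\[\Phi(t,\omega)=\frac{\E_\xi[Y^{1/2};\,Y>0]}{\E_\xi[Y^{-1/2};\,Y>0]}\, ,\qquad Y=t-\sum_{j\ge2}\omega_j(\xi_j^2-1)\, .\]
The map $(t,\omega)\mapsto Y$ is continuous from $\R\times\ell^2$ to $L^2$. When $\omega_2,\omega_3>0$, the density of $Y$ is bounded by $1/(2\sqrt{\omega_2\omega_3})$. So the numerator and the denominator of $\Phi$ are finite and continuous at such points.

Both are positive when $\sum_j\omega_j=\infty$. To see this, choose $J$ with $t+\sum_{j\le J}\omega_j>1+2\|\omega\|_2$. The events $\sum_{j\le J}\omega_j\xi_j^2\le1$ and $\sum_{j>J}\omega_j(\xi_j^2-1)\le2\|\omega\|_2$ are independent, have positive probability, and together imply $Y>0$.

Lemma~\ref{lem:airy} and the continuous mapping theorem now give convergence in law to $\Phi(b+\Xi,\omega)=\cM_b>0$. By~\eqref{eq:c1}, the variables $n^{-2/3}\|M\|_{\op}$ are bounded in $L^2$. Their expectations therefore converge to $\E\cM_b\in(0,\infty)$.
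\end{proof}

\end{document}
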